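\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introthm}{Theorem}
\newtheorem*{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{non}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Fp}{\mathbf{F}_{p}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hg}{\mathcal{H}}
\newcommand{\Nyg}{\mathcal{N}}
\newcommand{\THH}{\mathrm{THH}}
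\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title[Betti numbers of derived equivalent fourfolds]{Betti numbers of derived equivalent fourfolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

We prove that derived equivalent smooth projective fourfolds over any field have the same Betti numbers.
This follows from the derived invariance, in every dimension, of the second moment of the Betti numbers.

\tableofcontents

\section*{Introduction}

Orlov conjectured that the derived category of a smooth projective variety determines its rational motive
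\cite{Orl05}. In particular it should determine the Betti numbers
   $$b_{j}(X):=\dim H^{j}_{\text{\'et}}(X_{\bar k},\Q_{\ell}).$$
An equivalence does induce an isomorphism on cohomology, but this isomorphism only respects the parity of the
degree. The problem is to separate the degrees again.

Over the complex numbers this was done for threefolds by Popa and Schnell \cite{PS11}. Complex fourfolds were
settled recently by a signature argument (see the introduction of \cite{Kon26} for an account, and
\cite{Abu17} \cite{Abu26} for related results). In positive characteristic, threefolds were treated by Honigs
together with Achter, Casalaina-Martin and Vial \cite{Hon18}, and Antieau and Bragg obtained finer $p$-adic
invariants in the same range of dimensions \cite{AB22}. To our knowledge, the case of fourfolds has remained open.
The complex argument does not carry over. It rests on the Hodge--Riemann relations, and it proves the equality of
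the Hodge numbers, which fails in characteristic $3$ already for threefolds \cite{AdB23}. Our main result is the
following.

\begin{introthm}[\textbf{A}, see \ref{fourfolds}]
   Let $X$ and $Y$ be smooth projective fourfolds over a field $k$, and assume that there is a $k$-linear exact
   equivalence $D^{b}(X)\simeq D^{b}(Y)$. Then
      $$b_{j}(X)=b_{j}(Y)\quad\text{for all } j.$$
\end{introthm}

There is no restriction on the characteristic, and we assume neither liftability nor any standard conjecture.

Over a finite field, Orlov's conjecture predicts that $X$ and $Y$ even have the same zeta function. We do not prove
this in general, but we obtain the following case.

\begin{introcor}[see \ref{zeta}]
   If moreover $k$ is finite and $b_{2}(X)=1$, then $X$ and $Y$ have the same zeta function.
\end{introcor}

For a fourfold, the previously known invariants leave exactly one Betti number undetermined. The relation which
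we add holds in all dimensions. For $X$ of dimension $n$ we put
   $$v(X):=\sum_{j}(-1)^{j}(j-n)^{2}\,b_{j}(X).$$

\begin{introthm}[\textbf{B}, see \ref{invariance}]
   Let $X$ and $Y$ be derived equivalent smooth projective varieties of dimension $n\ge 1$ over a field. Then
      $$v(X)=v(Y)\quad\text{and}\quad c_{1}c_{n-1}(X)=c_{1}c_{n-1}(Y).$$
\end{introthm}

Let us explain why these two numbers appear together. Over the complex numbers, a Riemann--Roch identity of
Libgober and Wood \cite{LW90}, combined with Hodge theory, gives
   $$v(X)+\sum_{m}(-1)^{m}m^{2}\dim \HH_{m}(X)=\frac{n\,c_{n}(X)+2\,c_{1}c_{n-1}(X)}{3}.$$
The use of this identity to constrain Betti numbers goes back to Salamon \cite{Sal96}. In characteristic $p$ the
Hodge numbers determine neither the Betti numbers nor Hochschild homology, so the derivation breaks down. We replace
Hochschild homology by the minimal free resolution of $\pi_{\ast}\TC^{-}(X)$ over the regular graded ring
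$S=\pi_{\ast}\TC^{-}(\Fp)$. The Chern number on the right is then recovered from topological Hochschild homology with
coefficients in a line bundle.

\begin{introthm}[\textbf{C}, see \ref{moment theorem} and \ref{index theorem}]
   Let $X$ be a smooth projective $\Fp$-scheme of pure dimension $n\ge 1$.
   \begin{itemize}
      \item[(a)] We have
         $$v(X)+\sum_{l,m}(-1)^{l+m}m^{2}\dim\Tor_{l}^{S}(\pi_{\ast}\TC^{-}(X),\Fp)_{m}
           =\frac{n\,c_{n}(X)+2\,c_{1}c_{n-1}(X)}{3}.$$
      \item[(b)] Let $L$ be a line bundle which is a $p^{s}$-th power, with $s$ large in terms of $X$. Let $\F(X)$
         be the fibre of the Frobenius $F\colon \TR^{2}(X;L)\to\THH(X;L^{\otimes p})$. Then for $m\gg 0$
         $$\sum_{i\le m}(-1)^{i}\bigl(\len\pi_{i}\F(X)-\len\pi_{i}\THH(X;L^{\otimes p})\bigr)
           =-(p-1)\,c_{1}(L)\,c_{n-1}(X).$$
   \end{itemize}
\end{introthm}

The idea of extracting derived invariants from topological Hochschild homology is due to Antieau and Bragg
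\cite{AB22}. In part (a) we treat the pages of the motivic spectral sequence as $F$-gauges in the sense of
Fontaine--Jannsen \cite{FJ13} and Bhatt--Lurie \cite{Bha22}. This spectral sequence need not degenerate, but we show
that its differentials do not affect the second moment. In both parts we use the cyclotomic Frobenius to compare
lengths, as in Mathew's proof \cite{Mat20} of Kaledin's degeneration theorem.

\subsection*{Organization of the text}

Section \ref{moment section} proves part (a) of \textbf{Theorem C} and Section \ref{index section} proves part (b).
Apart from one Riemann--Roch computation and some notation, they are independent. Section \ref{derived section}
deduces \textbf{Theorem B} and \textbf{Theorem A} by specializing to a finite field.

\subsection*{Notations and conventions}

\begin{itemize}
   \item Varieties are geometrically connected. In Sections \ref{moment section} and \ref{index section}, however,
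         $X$ is any smooth projective $\Fp$-scheme of pure dimension $n\ge 1$, and Betti numbers, Euler characteristics
         and Chern numbers are taken over $\Fp$.
   \item We write $\len$ for the length of a finite abelian $p$-group, and $\chi(\G)=\sum(-1)^{j}\len H^{j}(X,\G)$ for a
         sheaf whose cohomology groups are of this kind. We abbreviate
         $\chi_{a}(L):=\chi(\Omega^{a}_{X}\otimes L)$.
   \item We write $\Perf(X)$ for the stable $\infty$-category of perfect complexes. Sheaves are Zariski sheaves, and
         truncations $\tau_{\le N}$, $\tau_{>N}$ are indexed homologically.
\end{itemize}

\section{The second moment of negative topological cyclic homology}\label{moment section}

\subsection{Recollections on Riemann--Roch}

The second of the following identities is the one of Libgober and Wood \cite{LW90}.

\begin{lem}\label{RR}
   For a line bundle $L$ on $X$ we have
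   \begin{itemize}
      \item[(a)] $\sum_{a}(-1)^{a}a\,\chi_{a}(L)=\frac{n}{2}c_{n}(X)-c_{1}(L)c_{n-1}(X)$,
      \item[(b)] $\sum_{a}(-1)^{a}(2a-n)^{2}\chi_{a}(\Oh)=\frac{1}{3}\bigl(n\,c_{n}(X)+2\,c_{1}c_{n-1}(X)\bigr)$.
   \end{itemize}
\end{lem}

\begin{proof}
   Let $x_{1},\dots,x_{n}$ be the Chern roots of the tangent bundle. Hirzebruch--Riemann--Roch gives
      $$\sum_{a}(-1)^{a}\chi_{a}(L)(1+y)^{a}
        =\int_{X}e^{c_{1}(L)}\prod_{i}\Bigl(x_{i}-y\Bigl(1-\frac{x_{i}}{2}+\frac{x_{i}^{2}}{12}-\dots\Bigr)\Bigr).$$
   The value at $y=0$ is $c_{n}$, and the first derivative there gives (a). For $L=\Oh$ the second derivative gives
      $$\sum_{a}(-1)^{a}a(a-1)\chi_{a}(\Oh)=\frac{n(n-1)}{4}c_{n}+\frac{c_{1}c_{n-1}-nc_{n}}{6}.$$
   Now (b) follows from $(2a-n)^{2}=4a(a-1)-4(n-1)a+n^{2}$.
\end{proof}

\subsection{Moments of graded modules}

\begin{non}\label{the ring S}
   By \cite[IV.4.13]{NS18} we have
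      $$S:=\pi_{\ast}\TC^{-}(\Fp)=\Z_{p}[\sigma,u]/(\sigma u-p),\qquad |\sigma|=2,\quad |u|=-2.$$
   Moreover $\THH(\Fp)=\TC^{-}(\Fp)/u$ and $\TP(\Fp)=\TC^{-}(\Fp)[u^{-1}]$, and the cyclotomic Frobenius
   $\varphi\colon\TC^{-}(\Fp)\to\TP(\Fp)$ sends $\sigma$ to a unit. The homogeneous maximal ideal of $S$ is generated
   by the regular sequence $(\sigma,u)$. Hence every finitely generated graded $S$-module has a finite graded free
   resolution.
\end{non}

\begin{defn}
   For a finitely generated graded $S$-module $M$ we put
      $$P_{M}(z):=\sum_{l,m}(-1)^{l+m}\dim\Tor_{l}^{S}(M,\Fp)_{m}\,e^{mz}\in\Q[[z]].$$
   We call $\mu(M):=P_{M}''(0)$ the \emph{second moment} of $M$.
\end{defn}

The series $P_{M}$ is additive in short exact sequences. Raising all degrees by one multiplies it by $-e^{z}$.

\begin{non}
   Suppose that $M$ is concentrated in even degrees. We put
      $$M^{+}:=M[\sigma^{-1}]_{0}\quad\text{and}\quad M^{-}:=M[u^{-1}]_{0}.$$
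   These are finitely generated $\Z_{p}$-modules, and both maps $M_{0}\to M^{\pm}$ become isomorphisms after inverting
   $p$. An isomorphism $\varphi\colon M^{+}\to M^{-}$, which is the structure of an $F$-gauge on $M$, therefore induces
   an automorphism $\varphi_{\Q}$ of $M_{0}[1/p]$.
\end{non}

The next lemma is the equality of the endpoints of the Hodge and Newton polygons, in a form which allows torsion.

\begin{lem}\label{first moment}
   Let $M$ be a finitely generated graded $S$-module concentrated in even degrees, and let
   $\varphi\colon M^{+}\to M^{-}$ be an isomorphism. Then
      $$P_{M}(z)\equiv\dim M_{0}[1/p]+2\,\mathrm{ord}_{p}(\det\varphi_{\Q})\,z \pmod{z^{2}}.$$
   In particular, $P_{M}$ is divisible by $z^{2}$ if $M$ is killed by a power of $p$.
\end{lem}

\begin{proof}
   For a map $f$ of $\Z_{p}$-modules with finite kernel and cokernel, write $[f]=\len\coker f-\len\ker f$. The integer
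      $$\iota(M):=[M_{0}\to M^{+}]-[M_{0}\to M^{-}]$$
   does not involve $\varphi$ and is additive in short exact sequences. If $M$ is free on one generator of degree $2i$,
   then $P_{M}=e^{2iz}$, and the relation $\sigma u=p$ gives $\iota(M)=i$. A finite free resolution now shows that
      $$P_{M}(z)\equiv\dim M_{0}[1/p]+2\iota(M)z \pmod{z^{2}}$$
   for every $M$. As $\varphi$ is an isomorphism, $\iota(M)$ is the difference of the indices of the two maps
   $M_{0}\to M^{-}$, one through $\varphi$ and one canonical. This difference is $\mathrm{ord}_{p}(\det\varphi_{\Q})$.
\end{proof}

\subsection{Recollections on the motivic filtration}

\begin{non}[\textbf{The Nygaard filtration}]\label{Nygaard}
   Let $\Nyg^{\ge i}W\Omega_{X}$ be the Nygaard filtration of the de Rham--Witt complex, which is the whole complex for
   $i\le 0$. We use the following facts from \cite[\S 8.1]{BMS19}.
   \begin{itemize}
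      \item[(a)] Multiplication by $p$ maps $\Nyg^{\ge i-1}W\Omega_{X}$ to $\Nyg^{\ge i}W\Omega_{X}$. The cofibre is the
                 Hodge filtration $\Omega_{X}^{\ge i}$, compatibly with the inclusions.
      \item[(b)] The divided Frobenius $\varphi/p^{i}\colon\Nyg^{\ge i}W\Omega_{X}\to W\Omega_{X}$ is an isomorphism for
                 $i>n$.
   \end{itemize}
   We form the graded $S$-module
      $$\Hg^{j}:=\bigoplus_{i\in\Z}H^{j}(X,\Nyg^{\ge i}W\Omega_{X}).$$
   Here the $i$-th summand has degree $2i$, the element $u$ acts by the inclusions, and $\sigma$ acts by the maps in (a).
   The summands are finitely generated over $\Z_{p}$, by (a) and the finiteness of crystalline cohomology. Furthermore
   $u$ is bijective in low degrees and $\sigma$ is bijective in high degrees. So $\Hg^{j}$ is finitely generated over
   $S$. It vanishes unless $0\le j\le 2n$. By (b), we have an isomorphism
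   $\varphi\colon(\Hg^{j})^{+}\to(\Hg^{j})^{-}$, for which $\varphi_{\Q}$ is the Frobenius on
   $H^{j}_{\mathrm{crys}}(X/\Z_{p})[1/p]$.
\end{non}

\begin{non}[\textbf{Weights}]\label{weights}
   By Katz and Messing \cite{KM74}, the characteristic polynomial of this Frobenius agrees with the $\ell$-adic one.
   It has degree $b_{j}(X)$ and integer coefficients, and its complex roots have absolute value $p^{j/2}$. In
   particular, the determinant is $\pm p^{jb_{j}(X)/2}$.
\end{non}

\begin{non}[\textbf{The spectral sequences}]\label{motivic}
   By \cite[Theorems 1.10 and 1.12]{BMS19} and Zariski descent, $\TC^{-}(X)$ and $\TP(X)$ carry complete exhaustive
   multiplicative filtrations. They give spectral sequences
      $$H^{j}(X,\Nyg^{\ge i}W\Omega_{X})\Longrightarrow\pi_{2i-j}\TC^{-}(X),\qquad
        H^{j}(X,W\Omega_{X})\Longrightarrow\pi_{2i-j}\TP(X).$$
   The canonical map and the cyclotomic Frobenius $\TC^{-}(X)\to\TP(X)$ are filtered. On the first pages they induce
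   the inclusions and the divided Frobenius maps respectively.

   We grade each page by the total degree $m=2i-j$. For $\Spec(\Fp)$ only $j=0$ occurs, so the pages of the first
   spectral sequence are graded $S$-modules. The differentials are $S$-linear of degree $-1$, and they raise $j$ by
   increasing amounts. Since $0\le j\le 2n$, only finitely many of them are nonzero. The last page is the associated
   graded of a finite filtration of $\pi_{\ast}\TC^{-}(X)$ by graded $S$-submodules. In particular,
   $\pi_{\ast}\TC^{-}(X)$ is finitely generated over $S$.
\end{non}

\subsection{The second moment formula}

We put $\mu(X):=\mu(\pi_{\ast}\TC^{-}(X))$.

\begin{thm}\label{moment theorem}
   We have
      $$v(X)+\mu(X)=\frac{n\,c_{n}(X)+2\,c_{1}c_{n-1}(X)}{3}.$$
\end{thm}

The main point is that $\mu(X)$ can be computed on the first page.

\begin{prop}\label{differentials}
   We have
      $$P_{\pi_{\ast}\TC^{-}(X)}(z)\equiv\sum_{j}(-1)^{j}e^{-jz}P_{\Hg^{j}}(z)\pmod{z^{3}}.$$
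\end{prop}

\begin{proof}
   The right-hand side is the series of the first page, and the left-hand side is that of the last page. Let $E$ be a
   page, let $B\subset E$ be the image of its differential, and let $E'$ be the next page. As the differential has
   degree $-1$, additivity gives
      $$P_{E}-P_{E'}=(1-e^{z})P_{B}.$$
   So it suffices to prove that $P_{B}$ is divisible by $z^{2}$.

   Localization is exact, so we may invert $u$ or $\sigma$ in the spectral sequence for $\TC^{-}(X)$. The canonical map
   identifies the first localization with the spectral sequence for $\TP(X)$. By \ref{Nygaard}(b), the Frobenius does
   the same for the second. Indeed, both maps are isomorphisms on the first page, and hence on all pages. We obtain an
   isomorphism of graded $\Z_{p}$-modules
      $$B[\sigma^{-1}]\simeq B[u^{-1}].$$

   After inverting $p$, both $u$ and $\sigma$ are units. The two identifications then differ by an automorphism of the
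   rationalized spectral sequence. On the term with indices $(j,i)$ this automorphism is $p^{-i}$ times the crystalline
   Frobenius. By \ref{weights}, its eigenvalues in total degree $m$ are algebraic numbers of absolute value $p^{-m/2}$.
   The differentials commute with it and change $m$, so they vanish rationally. Thus $B$ is killed by a power of $p$.

   We now apply \ref{first moment} to the even part of $B$, and to its odd part shifted by one degree. This shows that
   $P_{B}$ is divisible by $z^{2}$.
\end{proof}

\begin{proof}[Proof of \ref{moment theorem}]
   Write $b_{j}=b_{j}(X)$. By \ref{first moment} and \ref{weights} we have $P_{\Hg^{j}}\equiv b_{j}+jb_{j}z$ modulo
   $z^{2}$. So there are rational numbers $s_{j}$ with
      $$e^{-jz}P_{\Hg^{j}}(z)\equiv b_{j}+\tfrac{1}{2}s_{j}z^{2}\pmod{z^{3}},$$
   and \ref{differentials} says that $\mu(X)=\sum_{j}(-1)^{j}s_{j}$.

   The groups $\Tor^{S}_{\ast}(\Hg^{j},\Fp)$ are computed by the Koszul complex on $(\sigma,u)$. By \ref{Nygaard}(a),
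   the Koszul complex of $\bigoplus_{i}\Nyg^{\ge i}W\Omega_{X}$ in degree $2a$ is $\Omega^{a}_{X}$, placed in
   cohomological degree $a$. Taking Euler characteristics, we get
      $$\sum_{j}(-1)^{j}P_{\Hg^{j}}(z)=\sum_{a}(-1)^{a}\chi_{a}(\Oh)\,e^{2az}.$$
   After multiplication by $e^{-nz}$ this becomes
      $$\sum_{j}(-1)^{j}e^{(j-n)z}\bigl(b_{j}+\tfrac{1}{2}s_{j}z^{2}\bigr)
        \equiv\sum_{a}(-1)^{a}\chi_{a}(\Oh)\,e^{(2a-n)z}\pmod{z^{3}}.$$
   The second derivative at $0$ of the left-hand side is $v(X)+\mu(X)$. That of the right-hand side was computed in
   \ref{RR}(b).
\end{proof}

\section{A Chern number from topological Hochschild homology}\label{index section}

\subsection{Recollections on coefficients}

\begin{non}[\textbf{Bimodules}]\label{coefficients}
   Let $\C$ be a small spectral category and $M$ a $\C$-bimodule. For $r\ge 1$, the cyclic bar construction with $r$
   copies of $M$ gives a spectrum $\THH(\C;M^{\otimes r})$, on which $C_{r}$ acts by rotation. Lindenstrauss and McCarthy
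   refine this action, and obtain a fixed point spectrum
      $$\TR^{2}(\C;M):=\THH(\C;M^{\otimes p})^{C_{p}}.$$
   It sits in a cofibre sequence
      $$\THH(\C;M^{\otimes p})_{hC_{p}}\longrightarrow\TR^{2}(\C;M)\xrightarrow{\ R\ }\THH(\C;M),$$
   and it comes with the Frobenius
      $$F\colon\TR^{2}(\C;M)\longrightarrow\THH(\C;M^{\otimes p})^{hC_{p}}\longrightarrow\THH(\C;M^{\otimes p}).$$
   These constructions are functorial in the pair $(\C,M)$ and Morita invariant. On rings with bimodules they are lax
   symmetric monoidal. For the diagonal bimodule they give the usual $\TR^{2}$, and the action of $C_{r}$ is restricted
   from the circle. We refer to \cite{LM12}, \cite{CLMPZ} and \cite{KMN23}.
\end{non}

\begin{constr}\label{sheaves}
   A line bundle $L$ on $X$ defines, for each open $U\subset X$, the bimodule $\Hom(-,-\otimes L)$ over $\Perf(U)$.
   We put
      $$\E(U):=\TR^{2}(U;L),\qquad\T(U):=\THH(U;L^{\otimes p}),\qquad\F:=\fib(F\colon\E\to\T).$$
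   The spectrum $\THH(U;L)$ is the trace of the functor $-\otimes L$. Traces are additive in localization sequences
   \cite{HSS17}, so it satisfies Zariski descent. Homotopy orbits preserve Mayer--Vietoris squares, and therefore $\E$,
   $\T$ and $\F$ are sheaves of spectra. By Morita invariance, their values on $U=\Spec(A)$ can be computed from the
   ring $A$ and the module $L(U)$.
\end{constr}

\begin{non}[\textbf{Smooth algebras}]\label{Hesselholt}
   Let $A$ be a smooth $\Fp$-algebra of dimension $n$. We use the following results.
   \begin{itemize}
      \item[(a)] There are natural isomorphisms
            $$\pi_{\ast}\THH(A)\simeq\Omega^{\ast}_{A}[\sigma],\qquad
              \pi_{\ast}\TR^{2}(A)\simeq W_{2}\Omega^{\ast}_{A}[\sigma],$$
            with $|\sigma|=2$. Under these, $F$ and the transfer $V$ are the $\sigma$-linear extensions of the de
            Rham--Witt operators \cite[Theorem B]{Hes96}.
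      \item[(b)] The map $\TR^{2}(A)\to\THH(A)^{hC_{p}}$ is an isomorphism on $\pi_{i}$ for all $i$ above a bound
            depending only on $n$. Indeed, it is a base change of $\varphi\colon\THH(A)\to\THH(A)^{tC_{p}}$, to which
            \cite[Corollary 8.18]{BMS19} applies.
   \end{itemize}
\end{non}

\begin{defn}\label{index}
   Let $(\C,M)$ be as in \ref{coefficients}. The \emph{index} of $(\C,M)$ is
      $$\delta(\C,M):=\sum_{i\le m}(-1)^{i}\bigl(\len\pi_{i}\fib(F)-\len\pi_{i}\THH(\C;M^{\otimes p})\bigr),
        \qquad m\gg 0,$$
   provided that these sums are finite and independent of $m\gg 0$. For the pair associated with a line bundle $L$ on $X$
   we write $\delta(X,L)$.
\end{defn}

We will prove the following in the next two subsections.

\begin{thm}\label{index theorem}
   Let $L_{0}$ be a line bundle on $X$, and suppose that $X$ is covered by $c$ open sets on which $L_{0}$ is trivial.
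   Choose $s$ with $p^{s}>c$ and put $L=L_{0}^{\otimes p^{s}}$. Then $\delta(X,L)$ is defined, and
      $$\delta(X,L)=-(p-1)\,c_{1}(L)\,c_{n-1}(X).$$
\end{thm}

\begin{rem}
   One can always take $c=n+1$, because a line bundle on a projective scheme is trivial near any finite set of points.
\end{rem}

\subsection{The fibre of the Frobenius}

For $X=\Spec(\Fp)$, the sequence $\T\xrightarrow{V}\E\xrightarrow{F}\T$ is $\Z/p\to\Z/p^{2}\to\Z/p$ in each
nonnegative even degree. We need a version of this exactness on $X$.

\begin{prop}\label{high degrees}
   Under the assumptions of \ref{index theorem}, there is for all large $N$ an equivalence
      $$\tau_{>N}\T\simeq\tau_{>N}\F$$
   of sheaves of spectra on $X$.
\end{prop}

To lift $V$ to the fibre we need a nullhomotopy of $FV$. Locally one comes from the circle action, but this action does
not exist globally. We will use the action of a large cyclic group in its place.

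\begin{constr}\label{psi}
   Put $q=p^{s+1}$ and $T=\THH(\Fp)$. Let $\M_{q}$ and $\M_{\infty}$ be the $\infty$-categories of $T$-modules in spectra
   with an action of $C_{q}$ and of $S^{1}$ respectively. Let $\gamma$ be a generator of $C_{q}$. For $K\in\M_{q}$ we have
   natural maps of spectra
      $$V\colon K\to K^{hC_{p}},\qquad F\colon K^{hC_{p}}\to K,\qquad \nu:=\gamma-1\colon K\to K,$$
   and $FV$ is naturally homotopic to the sum of the elements of $C_{p}$. Since $\pi_{0}T=\Fp$, multiplication by $p$ is
   naturally null on the underlying spectrum of $K$. In $\Fp[C_{q}]$ we have
      $$\sum_{i=0}^{p-1}\gamma^{ip^{s}}=(\gamma-1)^{e},\qquad e:=p^{s}(p-1).$$
   We can therefore fix a homotopy $FV\simeq \nu^{e-1}\circ \nu$ which is natural in $K\in\M_{q}$.

   A path from $\gamma$ to $1$ in $S^{1}$ gives a nullhomotopy $\kappa$ of $\nu$ which is natural in $K\in\M_{\infty}$.
   The resulting nullhomotopy $\nu^{e-1}\circ\kappa$ of $FV$ defines a lift
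      $$\psi_{K}\colon K\longrightarrow\fib(F\colon K^{hC_{p}}\to K)$$
   of $V$. This is a natural transformation of exact functors from $\M_{\infty}$ to spectra.
\end{constr}

\begin{lem}\label{local exactness}
   Let $A$ be a smooth $\Fp$-algebra of dimension $n$. Then the cofibre of $\psi_{\THH(A)}$ has no homotopy in degrees
   above $n+1$.
\end{lem}

\begin{proof}
   Write $Q(K)$ for the cofibre of $\psi_{K}$. The ring $T^{hS^{1}}=\TC^{-}(\Fp)$ acts on every object of $\M_{\infty}$.
   In particular $\sigma$ acts on $Q(K)$ by functoriality. We first show:
   \begin{itemize}
      \item[($\ast$)] $Q(K)[\sigma^{-1}]=0$ for every $K\in\M_{\infty}$.
   \end{itemize}
   For $K=T$ this follows from \ref{Hesselholt}. In large even degrees, $V$ and $F$ form the short exact sequence
   $\Z/p\to\Z/p^{2}\to\Z/p$, and in large odd degrees all groups vanish.

   The element $u$ is an Euler class of the standard character of $S^{1}$. That is, $K/u$ is the function spectrum
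   $\mathrm{map}(S^{1}_{+},K)$ with the diagonal action. This has two consequences. First, $T/u$ is a shift of the free
   object $S^{1}_{+}\otimes T$, so $T$ generates $\M_{\infty}$ under colimits and shifts. Second, $C_{p}$ acts freely on
   $S^{1}$, so $K^{hC_{p}}/u$ is a finite limit of copies of $K$ and commutes with colimits in $K$.

   Now $T^{hC_{p}}$ is an algebra over $\TR^{2}(\Fp)$, so $(\sigma u)^{2}=p^{2}=0$ in its homotopy. Thus $u$ is nilpotent
   in $T^{hC_{p}}[\sigma^{-1}]$, and equivalences of modules over this ring can be detected modulo $u$. It follows that
   $K\mapsto K^{hC_{p}}[\sigma^{-1}]$ preserves colimits. So does $K\mapsto Q(K)[\sigma^{-1}]$, which proves ($\ast$).

   For $K=\THH(A)$, the spectrum $K/\sigma$ has no homotopy above degree $n$, and neither do its homotopy fixed points.
   Hence $Q(K)/\sigma=Q(K/\sigma)$ has no homotopy above degree $n+1$. So
   $\sigma\colon\pi_{i}Q(K)\to\pi_{i+2}Q(K)$ is bijective for $i>n+1$, and ($\ast$) forces these groups to vanish.
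\end{proof}

\begin{lem}\label{nilpotence}
   Let $\nu$ be an endomorphism of a sheaf of spectra $\G$ on $X$. If $\nu$ is nullhomotopic on each member of a cover by
   $c$ open sets, then $\nu^{c}$ is nullhomotopic.
\end{lem}

\begin{proof}
   By induction it suffices to consider a space $U'\cup U''$, an endomorphism $\nu'$ which is null on $U'$ and an
   endomorphism $\nu''$ which is null on $U''$, and to show that $\nu''\nu'$ is null. Let $j$ be the inclusion of $U'$.
   By adjunction, $\nu'$ is null on $j_{!}j^{\ast}\G$. So it factors through a map
   $g\colon\G/j_{!}j^{\ast}\G\to\G$. The source of $g$ is supported on a closed subset of $U''$, and hence is extended
   by zero from $U''$. By adjunction again, $\nu''g$ is null.
\end{proof}

\begin{proof}[Proof of \ref{high degrees}]
   We have $L^{\otimes p}=L_{0}^{\otimes q}$. So the action of $C_{p}$ on $\T$ extends to $C_{q}$, and $\T$ is a sheaf
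   with values in $\M_{q}$. On an open set $U$ on which $L_{0}$ is trivial, $\T|_{U}\simeq\THH(\Oh_{U})$ lifts to a sheaf
   with values in $\M_{\infty}$. There $\kappa$ is a nullhomotopy of $\nu$. Since $e-1\ge c$, Lemma \ref{nilpotence}
   provides a global nullhomotopy $H$ of $\nu^{e-1}$. The nullhomotopy $H\circ \nu$ of $FV\simeq \nu^{e-1}\circ \nu$ then
   defines a map
      $$\psi\colon\T\longrightarrow\F':=\fib(\T^{hC_{p}}\to\T)$$
   of sheaves on $X$.

   On $U$ we have the two nullhomotopies $H\circ \nu$ and $\nu^{e-1}\circ\kappa$. They are homotopic: they form two
   sides of the square $(t,t')\mapsto H_{t}\circ\kappa_{t'}$, whose other two sides are constant at the zero map.
   Therefore $\psi|_{U}$ is homotopic to the map of \ref{psi}. By \ref{local exactness}, $\psi$ is an isomorphism on
   homotopy sheaves in all large degrees. By \ref{Hesselholt}(b), the same holds for the natural map $\F\to\F'$.
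   Truncating both maps gives the claim.
\end{proof}

\subsection{Computing the index}

\begin{non}\label{beta}
   Let $\Fr$ be the absolute Frobenius of $X$, and let $B^{a}\subset Z^{a}\subset\Fr_{\ast}\Omega^{a}_{X}$ be the coherent
   subsheaves of exact and of closed forms. We put
      $$\beta_{a}:=\chi(B^{a}\otimes L),$$
   which is zero unless $1\le a\le n$. We have $\Fr_{\ast}\Omega^{a}_{X}/Z^{a}\simeq B^{a+1}$, and the Cartier isomorphism
   gives $Z^{a}/B^{a}\simeq\Omega^{a}_{X}$. Together with the projection formula, this yields
      $$\chi_{a}(L^{\otimes p})=\chi(\Fr_{\ast}\Omega^{a}_{X}\otimes L)=\chi_{a}(L)+\beta_{a}+\beta_{a+1}.$$
\end{non}

\begin{lem}\label{homotopy sheaves}
   The homotopy sheaves of $\E$, $\T$ and $\F$ are coherent $W_{2}\Oh_{X}$-modules. Those of $\E$ and $\T$ vanish in
   negative degrees. For $i\ge 0$, with sums over all $a\equiv i\bmod 2$ such that $0\le a\le i$, we have
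   \begin{itemize}
      \item[(a)] $\chi(\pi_{i}\T)=\sum_{a}\chi_{a}(L^{\otimes p})$,
      \item[(b)] $\chi(\pi_{i}\E)=\sum_{a}\bigl(\chi_{a}(L)+\chi_{a}(L^{\otimes p})\bigr)$,
      \item[(c)] $\chi(\coker(F\colon\pi_{i}\E\to\pi_{i}\T))=\sum_{a}\beta_{a+1}$.
   \end{itemize}
\end{lem}

\begin{proof}
   The sheaf $\E$ is a module over $\TR^{2}(\Oh_{X})$, and it is free of rank one wherever $L$ is trivial. So
   $\widetilde{L}:=\pi_{0}\E$ is an invertible $W_{2}\Oh_{X}$-module, and $R$ identifies its reduction to $\Oh_{X}$ with
   $L$. By \ref{Hesselholt}(a), the map $\pi_{i}\E\to\pi_{i}\T$ is obtained by tensoring the sum of the maps
      $$F\colon W_{2}\Omega^{a}_{X}\longrightarrow\Fr_{\ast}\Omega^{a}_{X}$$
   with $\widetilde{L}$. Here $W_{2}\Oh_{X}$ acts on the target through its quotient $\Oh_{X}$. This proves the coherence
   and (a). The image of $F$ is $Z^{a}$ \cite[I.3.11]{Ill79}, so its cokernel is $B^{a+1}$, which proves (c).

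   By \cite[I.3.9]{Ill79}, the kernel of the restriction $W_{2}\Omega^{a}_{X}\to\Omega^{a}_{X}$ contains
   $\Fr_{\ast}\Omega^{a}_{X}/B^{a}$, embedded by $V$. The quotient is identified by $dV$ with
   $\Fr_{\ast}\Omega^{a-1}_{X}/Z^{a-1}\simeq B^{a}$. Both identifications are $W_{2}\Oh_{X}$-linear, by the formula
   $xV(\omega)=V(F(x)\omega)$. Hence
      $$\chi(W_{2}\Omega^{a}_{X}\otimes\widetilde{L})=\chi_{a}(L)+\chi(\Fr_{\ast}\Omega^{a}_{X}\otimes L),$$
   which proves (b).
\end{proof}

\begin{proof}[Proof of \ref{index theorem}]
   By \ref{homotopy sheaves} and the descent spectral sequence, the homotopy groups of $\F(X)$ and $\T(X)$ are finite, and
   they vanish in degrees below $-n-1$. Choose an even integer $N>n$ as in \ref{high degrees}. For $\G\in\{\F,\T\}$,
   consider the fibre sequence
      $$(\tau_{>N}\G)(X)\longrightarrow\G(X)\longrightarrow(\tau_{\le N}\G)(X).$$
   The last term has no homotopy above degree $N$. So for $m\ge N$ we obtain
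      $$\sum_{i\le m}(-1)^{i}\len\pi_{i}\G(X)
        =\sum_{i\le m}(-1)^{i}\len\pi_{i}(\tau_{>N}\G)(X)+\sum_{i\le N}(-1)^{i}\chi(\pi_{i}\G).$$
   By \ref{high degrees}, the first sum on the right is the same for $\F$ and for $\T$. Thus the index is defined, and
      $$\delta(X,L)=\sum_{i\le N}(-1)^{i}\bigl(\chi(\pi_{i}\F)-\chi(\pi_{i}\T)\bigr).$$
   As $N$ is even, the long exact sequence of $\F\to\E\to\T$ turns this into
      $$\delta(X,L)=\sum_{i=0}^{N}(-1)^{i}\bigl(\chi(\pi_{i}\E)-2\chi(\pi_{i}\T)\bigr)
        +\chi\bigl(\coker(\pi_{N+1}\E\to\pi_{N+1}\T)\bigr).$$

   By \ref{homotopy sheaves} and \ref{beta} we have
      $$\chi(\pi_{i}\E)-2\chi(\pi_{i}\T)=-(\beta_{1}+\dots+\beta_{i+1}).$$
   So the sum over $i$ equals $-\sum_{a\text{ odd}}\beta_{a}$. By \ref{homotopy sheaves}(c), the remaining term equals
   $\sum_{a\text{ even}}\beta_{a}$. Therefore
   \begin{align*}
      \delta(X,L)=\sum_{a}(-1)^{a}\beta_{a}&=\sum_{a}(-1)^{a}a\,(\beta_{a}+\beta_{a+1})\\
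         &=\sum_{a}(-1)^{a}a\,\bigl(\chi_{a}(L^{\otimes p})-\chi_{a}(L)\bigr).
   \end{align*}
   By \ref{RR}(a) this is $-(p-1)c_{1}(L)c_{n-1}(X)$.
\end{proof}

\section{Betti numbers under derived equivalence}\label{derived section}

\subsection{Recollections on Fourier--Mukai partners}

From now on, $X$ and $Y$ are smooth projective varieties over a field $k$, with a $k$-linear exact equivalence
$D^{b}(X)\simeq D^{b}(Y)$. We write $H^{j}(X)$ for $H^{j}_{\text{\'et}}(X_{\bar k},\Q_{\ell})$.

\begin{non}[\textbf{Kernels}]\label{kernels}
   By Orlov's representability theorem \cite{Orl03}, the equivalence and its inverse are given by perfect complexes on
   $X\times Y$ whose convolutions are the structure sheaves of the diagonals. In particular, we get a $k$-linear
   equivalence $\Phi\colon\Perf(X)\to\Perf(Y)$. Comparing the kernels of its two adjoints shows that
   $\dim X=\dim Y=:n$, and that there is an equivalence of functors
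      $$\Phi(-\otimes\omega_{X})\simeq\Phi(-)\otimes\omega_{Y}.$$
   See \cite[Chapter 5]{Huy06}.
\end{non}

\begin{non}[\textbf{Known invariants}]\label{known}
   We use two results on cohomology, both valid over any field.
   \begin{itemize}
      \item[(a)] The Mukai vector of the kernel induces Galois equivariant isomorphisms
            $$\bigoplus_{i}H^{2i}(X)(i)\simeq\bigoplus_{i}H^{2i}(Y)(i),\qquad
              \bigoplus_{i}H^{2i+1}(X)(i)\simeq\bigoplus_{i}H^{2i+1}(Y)(i).$$
            See for example \cite{Hon18}. In particular $c_{n}(X)=\sum_{j}(-1)^{j}b_{j}(X)$ equals $c_{n}(Y)$.
      \item[(b)] The abelian varieties $\mathrm{Pic}^{0}(X)_{\mathrm{red}}$ and $\mathrm{Pic}^{0}(Y)_{\mathrm{red}}$ are
            isogenous over $k$, so that $H^{1}(X)\simeq H^{1}(Y)$. This is the theorem of Popa and Schnell \cite{PS11}, as
            extended to arbitrary fields in the appendix of \cite{Hon18}.
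   \end{itemize}
\end{non}

\subsection{The invariance of the second moment}

\begin{thm}\label{invariance}
   If $n\ge 1$, then $c_{1}c_{n-1}(X)=c_{1}c_{n-1}(Y)$ and $v(X)=v(Y)$.
\end{thm}

\begin{proof}
   We first reduce to a finite prime field. The varieties, the two kernels and the identifications of their convolutions
   are defined over a finitely generated subring of $k$. We may assume that $\ell$ is invertible in this ring and that
   both models are smooth and projective. The kernels then induce an equivalence between the fibres at any closed point.
   Betti numbers and Chern numbers are constant in smooth projective families. So we may assume that $k$ is finite, of
   characteristic $p$. We now regard $X$ and $Y$ as $\Fp$-schemes. This multiplies all Betti numbers and Chern numbers by
   $[k:\Fp]$, and it does not change the canonical bundles.

   By \ref{kernels}, for every $s$ the equivalence $\Phi$ identifies the bimodules associated with
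   $\omega_{X}^{\otimes p^{s}}$ and $\omega_{Y}^{\otimes p^{s}}$. The index depends only on the category and the bimodule.
   So for large $s$, Theorem \ref{index theorem} gives
      $$(p-1)p^{s}\,c_{1}c_{n-1}(X)=\delta(X,\omega_{X}^{\otimes p^{s}})=\delta(Y,\omega_{Y}^{\otimes p^{s}})
        =(p-1)p^{s}\,c_{1}c_{n-1}(Y).$$
   This proves the first assertion.

   As $\Phi$ is $\Fp$-linear, it induces an isomorphism of graded $S$-modules
   $\pi_{\ast}\TC^{-}(X)\simeq\pi_{\ast}\TC^{-}(Y)$. Hence $\mu(X)=\mu(Y)$. We also have $c_{n}(X)=c_{n}(Y)$ by
   \ref{known}(a). The second assertion now follows from \ref{moment theorem}.
\end{proof}

\subsection{Fourfolds}

\begin{thm}\label{fourfolds}
   If $n=4$, then $b_{j}(X)=b_{j}(Y)$ for all $j$.
\end{thm}

\begin{proof}
   We have $b_{0}=1$, and $b_{j}=b_{8-j}$ by Poincar\'e duality. By \ref{known}, the numbers
      $$b_{1},\qquad 2b_{1}+2b_{3},\qquad 2+2b_{2}+b_{4}$$
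   agree for $X$ and $Y$. By \ref{invariance}, so does
      $$v=32-18b_{1}+8b_{2}-2b_{3}.$$
   These four numbers determine $b_{1}$, $b_{3}$, $b_{2}$ and $b_{4}$, in this order.
\end{proof}

\begin{cor}\label{zeta}
   Assume that $n=4$ and that $k$ is finite. Then $X$ and $Y$ have the same zeta function in each of the following cases.
   \begin{itemize}
      \item[(a)] $b_{2}(X)=1$.
      \item[(b)] Every eigenvalue of Frobenius on $\bigoplus_{i}H^{2i}(X)(i)$, other than $1$, has multiplicity at most
                 two.
   \end{itemize}
\end{cor}

\begin{proof}
   We claim that $1$ is the only eigenvalue of Frobenius on $H^{2}(X)(1)$ and on $H^{2}(Y)(1)$. In case (a), both spaces
   are spanned by an ample class, by \ref{fourfolds}. In case (b), the assumption also holds for $Y$, by \ref{known}(a).
   By the hard Lefschetz theorem, an eigenvalue on $H^{2}(1)$ occurs again on $H^{4}(2)$ and on $H^{6}(3)$, which proves
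   the claim.

   As $b_{2}(X)=b_{2}(Y)$, the characteristic polynomials on $H^{2}$ agree. They agree on $H^{1}$ by \ref{known}(b).
   Hard Lefschetz gives $H^{8-j}(4-j)\simeq H^{j}$ for $j\le 4$. So \ref{known}(a) shows that they agree on $H^{3}$ and
   $H^{4}$, and hence in all degrees.
\end{proof}

In dimension five we obtain one new relation, which leaves one Betti number undetermined.

\begin{cor}
   If $n=5$, then $b_{3}(X)-2b_{2}(X)=b_{3}(Y)-2b_{2}(Y)$. In particular, all Betti numbers of $X$ and $Y$ agree as soon as
   $b_{2}(X)=b_{2}(Y)$.
\end{cor}

\begin{proof}
   By \ref{known}, the numbers $b_{1}$, $b_{2}+b_{4}$ and $2b_{3}+b_{5}$ agree for $X$ and $Y$. It remains to apply
   \ref{invariance} to
      $$v=50-32b_{1}+2(b_{2}+b_{4})-8(b_{3}-2b_{2}).\qedhere$$
\end{proof}

\end{document}
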